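\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\CV}{\mathcal V}
\newcommand{\one}{\mathbf 1}

\title{\bfseries Gibbs dynamics for the cubic Schr\"odinger equation\\ on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Wick ordered defocusing cubic Schr\"odinger equation on an arbitrary closed Riemannian surface, with the Laplace--Beltrami operator or the Anderson operator as linear part. For almost every initial condition under the Gibbs measure, the spectral truncations converge for all times to a flow that preserves this measure. The flow is the only solution whose time marginals have densities bounded in $L^2$ with respect to the free field. The proof needs no local well-posedness theory. It rests on an Osgood type estimate for the difference of two solutions, which comes from a bound on the square of the free field up to a commutator with the linear part.
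\end{abstract}

\section{Introduction}

The defocusing cubic Schr\"odinger equation on a closed connected Riemannian surface $\CS$ reads
\begin{equation}\label{NLS}
i\partial_tu=Lu+{:}|u|^2u{:}\,.
\end{equation}
We have in mind two choices for $L$. One is $1-\Delta$. The other is the Anderson operator $H=-\Delta+\xi$, with $\xi$ a white noise, shifted by a constant so as to be positive. In this case the environment $\xi$ is fixed throughout.

Let $(e_j)$ be a real orthonormal basis with $Le_j=\lambda_je_j$. Set $\CH^s=L^{-s/2}L^2(\CS)$ and $\Pi_N=\one_{[0,N]}(\sqrt L)$. The free field is the law $\mu$ of
\[
\phi=\sum_j\lambda_j^{-1/2}g_je_j,
\]
where the $g_j$ are independent complex Gaussians with $\E|g_j|^2=1$. It is not supported on functions, so the nonlinearity has to be renormalized. With $\sigma_N(x)=\E|\Pi_N\phi(x)|^2$, we put
\[
\CN_N(\phi)=\big(|\Pi_N\phi|^2-2\sigma_N\big)\Pi_N\phi,\qquad
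\CV_N(\phi)=\frac12\int_\CS\big(|\Pi_N\phi|^4-4\sigma_N|\Pi_N\phi|^2+2\sigma_N^2\big).
\]
The truncated equation
\begin{equation}\label{NLSN}
i\partial_tu=Lu+\Pi_N\CN_N(u)
\end{equation}
is a finite dimensional Hamiltonian system with conserved mass on the range of $\Pi_N$, and it is linear on the orthogonal complement. Its flow $\Phi^N_t$ is thus global and preserves $\rho_N=Z_N^{-1}e^{-\CV_N}\mu$. As $N\to\infty$, the measures $\rho_N$ converge to the Gibbs measure $\rho$, which is equivalent to $\mu$, and $\CN_N$ converges in $L^2(\mu;\CH^{-s})$ for $s>0$ to a limit $\CN_\infty(\phi)={:}|\phi|^2\phi{:}$. The problem is to decide whether the flows converge as well.

\medskip

Bourgain \cite{Bo96} solved it for the Laplacian on the square torus, where Deng, Nahmod and Yue \cite{DNY} later treated all odd powers. Both works rely on the Fourier basis and on lattice point counting. On a general surface, the deterministic theory of Burq, G\'erard and Tzvetkov \cite{BGT} works in $H^s$ for $s>1/2$, far from the support of $\rho$. Burq, Thomann and Tzvetkov \cite{BTT} and Oh and Thomann \cite{OT} obtained stationary solutions by compactness. These live on an enlarged probability space, and uniqueness was left open. On the round sphere, Burq, Camps, Sun and Tzvetkov \cite{BCST} showed that the smoothing used by Bourgain fails, and developed for this problem a quasilinear method based on spherical harmonics.

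For the Anderson operator, the equation was studied with more regular data in \cite{DW,GUZ,MZ}. Invariance of the Gibbs measure is known in dimension one \cite{DM}, and in dimension two for the wave and heat dynamics \cite{BDZ,EMR}. To our knowledge, the problem was open for the Laplace--Beltrami operator of a general surface, and for the Anderson operator on every surface, the torus included. We solve it in both cases.

\begin{theorem*}
Let $L$ be in ground state form, in the sense of Definition \ref{DefGS}. This covers $1-\Delta$ and, almost surely, $H+c$ for any $c>-\inf\operatorname{Spec}H$. There is a measurable map $\Phi:\CH^{-1}\to C(\R,\CH^{-1})$ with the following properties.
\begin{enumerate}
\item[(i)] For all $s,T>0$ there is $\gamma>0$ such that, for $N$ large,
\[
\rho\Big(\sup_{|t|\le T}\|\Phi^N_t\phi-\Phi_t\phi\|_{\CH^{-s}}>e^{-(\log N)^\gamma}\Big)\le e^{-(\log N)^\gamma}.
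\]
In particular $\Phi^{2^n}\phi\to\Phi\phi$ in $C(\R,\CH^{-s})$ for almost every $\phi$.
\item[(ii)] For almost every $\phi$, the path $\Phi\phi$ solves \eqref{NLS} in Duhamel form with initial value $\phi$. Each $\Phi_t$ preserves $\rho$, and $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost everywhere for all $t,t'$.
\item[(iii)] Let $u\in C(\R,\CH^{-1})$ be a random solution of \eqref{NLS}, on any probability space. If the laws of the $u(t)$ have densities with respect to $\mu$ that are bounded in $L^2(\mu)$, then $u=\Phi(u(0))$ almost surely.
\end{enumerate}
\end{theorem*}

By (iii), stationary solutions with marginal $\rho$, such as those of \cite{OT}, are functions of their initial condition. We claim no novelty for the construction of the flow on the torus or the round sphere without potential. We do not describe the structure of the solutions as \cite{Bo96,DNY} do, and our argument does not reach higher powers.

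\medskip

Let us explain the proof. If $v,v'$ are the projections of two solutions on frequencies below $M$, then $y=v-v'$ satisfies, up to a small forcing,
\[
\frac{d}{dt}\|y\|^2_{L^2}\le\|vy\|^2_{L^2}+\|v'y\|_{L^2}^2.
\]
At each time $v$ looks like a free field, so $\|v\|_\infty^2$ is of order $(\log M)^2$. This is too large for a Gronwall argument. However, a Schr\"odinger wave cannot stay on the peaks of $v$. We express this through the operator inequality
\begin{equation}\label{Heur}
\Pi_M|v|^2\Pi_M\le C\log M\,\log\log M+i[L,Q],
\end{equation}
with $Q$ small. The commutator is absorbed in a modified energy. The remaining rate satisfies Osgood's condition, so the estimate can be iterated up to any time, with $M$ replaced by $\sqrt M$ at each step.

What we need on $L$ comes from the approach of Bailleul, Dang and Mouzard \cite{BDM} to the Anderson operator and its free field. They conjugate $H$ by its ground state to get Gaussian heat kernel bounds, and they compare it with $-\Delta$ at small scales. We sharpen this comparison until it only loses logarithms, which carries localization properties of thin spectral windows from $-\Delta$ to $L$.

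Several other ideas are borrowed. The Osgood iteration is that of Yudovich \cite{Yu}, see \cite{Og} for a Schr\"odinger version in the energy space. Proving uniqueness among flows with controlled marginals is in the spirit of DiPerna and Lions \cite{DL}. The smallness of a random potential on a thin energy shell appears in \cite{Bo02}, and the modified energy is a standard normal form.

\medskip

Section \ref{STools} collects our tools, and Section \ref{SComp} compares $L$ with the Laplace--Beltrami operator. Section \ref{SField} deals with the free field. We prove \eqref{Heur} in Section \ref{SSquare} and construct the dynamics in Section \ref{SDyn}.

\section{Tools for the analysis}\label{STools}

We write $\|\cdot\|$ for the norm of $L^2(\CS)$ and for the corresponding operator norm. A bounded function is identified with its multiplication operator. Implicit constants may depend on $\CS$ and $L$.

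\medskip

$\rhd$ \textit{Operators in ground state form.}

\begin{definition}\label{DefGS}
We say that $L$ is in ground state form if it is the self-adjoint operator associated with
\[
q(f)=\int_\CS h^2|\nabla(f/h)|^2+m_0\|f\|^2,\qquad f\in hH^1(\CS),
\]
where $m_0>0$, $h=e^W$, and $W$ is a real function such that, for some $\beta\ge1$,
\[
|W(x)-W(y)|\lesssim d(x,y)\log^\beta\big(e+d(x,y)^{-1}\big).
\]
\end{definition}

Then $h^{-1}(L-m_0)h$ is a uniformly elliptic weighted Laplacian. By the Nash--Moser--Aronson theory \cite{SC}, there is $\alpha\in(0,1)$ such that the kernel $p_t$ of $e^{-tL}$ satisfies, for $t\le1$,
\begin{equation}\label{Heat}
0\le p_t(x,y)\le Ct^{-1}e^{-d(x,y)^2/(Ct)},\qquad \|e^{-tL}\|_{L^\infty\to C^\alpha}\le Ct^{-\alpha/2}.
\end{equation}
Taking $t=K^{-2}$ and summing over dyadic scales, we get for $1\le K\le K'$
\begin{equation}\label{Diag}
\|\Pi_K\|_{L^2\to L^\infty}\lesssim K,\qquad \sigma_K\lesssim\log(2K),\qquad \sigma_{K'}-\sigma_K\lesssim\log(2K'/K).
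\end{equation}
In particular $\Pi_K$ has rank $O(K^2)$, and $\|f\|_{C^\alpha}\lesssim K^{1+\alpha}\|f\|_\infty$ on its range.

A Lipschitz function $y$ satisfies $q(yf)^{1/2}\lesssim\|y\|_\infty q(f)^{1/2}+\|\nabla y\|_\infty\|f\|$. Mollifying a function $y\in C^\alpha$ at scale $1/R$, we deduce for $1\le K\le R$
\begin{equation}\label{Prod}
\|(1-\Pi_R)\,y\,\Pi_K\|\lesssim\frac KR\|y\|_\infty+R^{-\alpha}\|y\|_{C^\alpha}.
\end{equation}

We also use a comparison of forms. Let $A,A_0$ be positive operators with forms $q_A,q_{A_0}$, and let $U$ be a real function with $\|U-1\|_\infty\le\epsilon\le1/2$. Assume that $U$ maps the domain of $q_{A_0}$ onto that of $q_A$, and that $|q_A(Uf)-q_{A_0}(f)|\le\epsilon\, q_{A_0}(f)$. Then $U^{-1}A^{-1}U^{-1}$ lies between $(1+\epsilon)^{-1}A_0^{-1}$ and $(1-\epsilon)^{-1}A_0^{-1}$, so
\begin{equation}\label{Forms}
\|A^{-1}-A_0^{-1}\|\lesssim\epsilon\,\|A_0^{-1}\|.
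\end{equation}

$\rhd$ \textit{Spectral clusters.} Sogge's estimates \cite{So} say that for $a\ge1$ the projector $\one_{[a,a+1]}(\sqrt{-\Delta})$ has norm $O(a^{1/6})$ from $L^2$ to $L^6$, and $O(a^{1/2})$ from $L^2$ to $L^\infty$.

\medskip

$\rhd$ \textit{Gaussian estimates.} By hypercontractivity, a Hilbert space valued Gaussian polynomial $X$ of degree $k$ satisfies $\|X\|_{L^p}\le p^{k/2}\|X\|_{L^2}$ for $p\ge2$. The noncommutative Khintchine inequality \cite[Section 9.8]{Pi} gives, for $n\times n$ matrices $A_j$ and $p\ge2$,
\begin{equation}\label{NCK}
\Big(\E\Big\|\sum_jg_jA_j\Big\|^p\Big)^{1/p}\lesssim\sqrt{p+\log n}\;\max\Big(\Big\|\sum_jA_j^*A_j\Big\|,\Big\|\sum_jA_jA_j^*\Big\|\Big)^{1/2}.
\end{equation}

\section{Comparison with the Laplace--Beltrami operator}\label{SComp}

\subsection{The Anderson ground state}

The operator $1-\Delta$ is in ground state form with $h=1$. Let us check that the Anderson operator also is. We use the following facts from \cite[Sections 2--4]{BDM}, where $\mathsf P$ denotes the paraproduct.
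\begin{itemize}
\item The operator $H$ is the norm resolvent limit in probability of smooth Schr\"odinger operators $H_\varepsilon$. Their lowest eigenvalues $E_\varepsilon$ converge to that of $H$, say $E_*$. Their ground states $h_\varepsilon$ converge uniformly to the ground state $h$ of $H$, which is H\"older continuous and has a positive minimum.
\item For a large random $z_0$, set $T\zeta=(z_0-\Delta)^{-1}\mathsf P_h\zeta$. The map $T$ is bounded from $C^{-s}$ to $C^{2-s}$ for $s\in\{1/2,3/2\}$, and $h+T\xi\in C^{3/2}$. The last property is the Schauder estimate for the conjugated operator $H^\sharp$, applied to its eigenfunction $h+T\xi$.
\end{itemize}

\begin{proposition}
Almost surely, $H+c$ is in ground state form for every $c>-E_*$, with $\beta=3/2$.
\end{proposition}

\begin{proof}
The operator $H_\varepsilon-E_\varepsilon+1$ has the form $q$ of Definition \ref{DefGS}, with $h_\varepsilon$ in place of $h$ and $m_0=1$. Apply \eqref{Forms} with $U=h_\varepsilon/h$ along an almost surely convergent subsequence. This shows that $H-E_*+1$ has the form $q$ built from $h$.

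It remains to bound the modulus of continuity of $h$. Let $\xi=\sum_{j\ge1}\xi_j$ be a smooth dyadic decomposition in the spectrum of $\sqrt{-\Delta}$. We have $\E\,\xi_j(x)^2\lesssim4^j$. A union bound on a net of size $2^{Cj}$ then gives $\|\xi_j\|_\infty\lesssim\sqrt j\,2^j$ almost surely, with a random constant. Hence
\[
\|T\xi_j\|_{C^{1/2}}\lesssim\sqrt j\,2^{-j/2},\qquad\|T\xi_j\|_{C^{3/2}}\lesssim\sqrt j\,2^{j/2},
\]
and $\|\nabla T\xi_j\|_\infty\lesssim\sqrt j$ by interpolation. For two points at distance $r$, use the gradient bound when $2^j\le1/r$ and the $C^{1/2}$ bound otherwise. The increment of $T\xi$ is $O(r\log^{3/2}(e+1/r))$. The same holds for $h$ and for $\log h$.
\end{proof}

\subsection{Spectral windows}

From now on $L$ is any operator in ground state form.

\begin{lemma}\label{LemRes}
For $a\ge2$ we have $\|(L+a^2)^{-1}-(-\Delta+a^2)^{-1}\|\lesssim a^{-3}\log^\beta a$.
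\end{lemma}

\begin{proof}
We may assume that $a$ is large. Put $\epsilon=a^{-1}\log^\beta a$ and let $W_a$ be a mollification of $W$ at scale $1/a$. Then $\|W-W_a\|_\infty\lesssim\epsilon$ and $\|\nabla W_a\|_\infty\lesssim a\epsilon$. The function $U=e^{W-W_a}$ maps $H^1$ onto $hH^1$, and
\[
q(Uf)+a^2\|Uf\|^2=\int_\CS U^2\big(|\nabla f-f\nabla W_a|^2+(m_0+a^2)|f|^2\big)=(1+O(\epsilon))\int_\CS\big(|\nabla f|^2+a^2|f|^2\big).
\]
We conclude with \eqref{Forms}.
\end{proof}

\begin{proposition}\label{PropWin}
(i) Let $1\le w\le a/2$ and $r\ge1/a$. For every $x\in\CS$,
\[
\big\|\one_{B(x,r)}\one_{[a,a+w]}(\sqrt L)\big\|\lesssim(rw)^{1/2}+(ar)^{-1}+w^{-1}\log^\beta a.
\]
(ii) Let $K\ge2$, $0\le a\le K$ and $I=[a^2,a^2+K^{3/2}]$. Then
\[
\|\one_I(L)\|_{L^2\to L^\infty}\lesssim K^{3/4},\qquad\|\one_I(L)\|_{L^2\to L^4}\lesssim K^{9/16}a^{-1/4}.
\]
\end{proposition}

\begin{proof}
For $1\le w\le a/2$, set $E=\one_{[a,a+w]}(\sqrt L)$ and $E'=\one_{[a-w,a+2w]}(\sqrt{-\Delta})$. Then $E$ is the spectral projector of $(L+a^2)^{-1}$ on an interval, and $1-E'$ is a spectral projector of $(-\Delta+a^2)^{-1}$ on a set at distance $\gtrsim wa^{-3}$ from that interval. Lemma \ref{LemRes} and the $\sin\Theta$ theorem of Davis and Kahan \cite{DK} give
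\begin{equation}\label{DKeq}
\|(1-E')E\|\lesssim w^{-1}\log^\beta a.
\end{equation}

(i) By \eqref{DKeq} it is enough to bound $\|\one_{B(x,r)}f\|$ for a unit vector $f$ in the range of $E'$, and we may assume that $r$ is small. We use a Morawetz multiplier. The function $g=(-\Delta-a^2)f$ satisfies $\|g\|\lesssim aw$, and $\|\nabla f\|\lesssim a$. Let $\psi$ be $(r^2+d(x,\cdot)^2)^{1/2}$ times a fixed cutoff near $x$. Then
\[
\nabla^2\psi\ge cr^{-1}\one_{B(x,2r)}-C,\qquad|\nabla\psi|\lesssim1,\qquad|\Delta\psi|\lesssim r^{-1},\qquad|\Delta^2\psi|\lesssim r^{-3}.
\]
The identity
\[
\operatorname{Re}\langle g,2\nabla\psi\cdot\nabla f+f\Delta\psi\rangle=2\int_\CS\nabla^2\psi(\nabla f,\nabla\bar f)-\frac12\int_\CS|f|^2\Delta^2\psi
\]
yields $\int_{B(x,2r)}|\nabla f|^2\lesssim a^2rw+r^{-2}$. Now pair $g$ with $\zeta f$, where $\zeta$ is a cutoff equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$. This gives
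\[
a^2\int_{B(x,r)}|f|^2\lesssim a^2rw+r^{-2}+aw,
\]
and $aw\le a^2rw$.

(ii) If $a\le2K^{3/4}$, both bounds follow from \eqref{Diag}. Otherwise take $w=K^{3/2}/a\in[a^{1/2},a/2]$, so that $\one_I(L)\le E$. Write an element $f$ of the range of $E$ as $e^{-L/a^2}f'$, with $f'$ in that range and $\|f'\|\lesssim\|f\|$. By \eqref{Heat}, the operator $e^{-L/a^2}$ is bounded on $L^p$, and its norm from $L^2$ to $L^p$ is $O(a^{1-2/p})$. We bound $E'f'$ with Sogge's estimates on $O(w)$ unit clusters, and $(1-E')f'$ with \eqref{DKeq}. This gives
\[
\|E\|_{L^2\to L^\infty}\lesssim(aw)^{1/2}+\frac{a\log^\beta a}w\lesssim K^{3/4},\qquad
\|E\|_{L^2\to L^6}\lesssim a^{1/6}w^{1/2}+\frac{a^{2/3}\log^\beta a}w\lesssim K^{3/4}a^{-1/3}.
\]
Interpolate the second bound with $\|E\|\le1$.
\end{proof}

\section{Free field and Gibbs measure}\label{SField}

\subsection{Wick powers}

\begin{lemma}\label{LemWick}
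For $M\ge2$ and $2\le N\le N'<\infty$,
\[
\E\|\Pi_M(\CN_{N'}-\CN_N)\|^2\lesssim\frac{M^2\log^2N}{N^2},\qquad\E\|\Pi_M\CN_N\|^2\lesssim\log^3M,\qquad\E|\CV_{N'}-\CV_N|^2\lesssim\frac{\log^3N}{N^2}.
\]
\end{lemma}

\begin{proof}
Let $G_N$ be the kernel of $\Pi_NL^{-1}$. By Wick's formula, $\CN_{N'}-\CN_N$ has covariance kernel $2(G_{N'}^3-G_N^3)$, and $\E|\CV_{N'}-\CV_N|^2=\iint(G_{N'}^4-G_N^4)$. The powers are taken pointwise.

Multiplying a kernel pointwise by a positive definite kernel $G$ multiplies its operator norm by at most $\sup_xG(x,x)$. Since $\|G_{N'}-G_N\|\le N^{-2}$, the operator with kernel $G_{N'}^n-G_N^n$ has norm $O(N^{-2}\log^{n-1}N)$ for $N'\le2N$. Dyadic summation extends this to all $N'$. The first and third bounds follow, as $\Pi_M$ has rank $O(M^2)$.

For $N\le M$, the second bound follows from $\E\|\CN_N\|^2=2\int\sigma_N^3$. For $N>M$, compare $\CN_N$ with $\CN_M$.
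\end{proof}

Thus $\CN_N$ converges in $L^2(\mu;\CH^{-s})$ for all $s>0$, and the lemma extends to infinite indices. We also have $\CV_N\ge-C\log^2N$. Together with the third bound and hypercontractivity, this is the input of Nelson's argument \cite{Si,OT}, which bounds $e^{-\CV_N}$ in every $L^p(\mu)$ uniformly in $N$. Jensen's inequality gives $Z_N\ge1$. So $\rho=Z^{-1}e^{-\CV_\infty}\mu$ is equivalent to $\mu$, and
\begin{equation}\label{Gibbs}
\sup_N\|d\rho_N/d\mu\|_{L^2(\mu)}<\infty,\qquad\|\rho_N-\rho\|_{TV}\lesssim N^{-1/2}.
\end{equation}

\subsection{Multiplication by the free field}

Fix a large $M$ and set $\ell=\log M$. For a nonnegative random variable $X$, we write
\[
X\preceq a\qquad\text{if}\qquad\|X\|_{L^{r\ell}(\mu)}\le C_r\,a\quad\text{for every }r\ge1,
\]
with $C_r$ independent of $M$ and of all other parameters. Such bounds can be added and multiplied. They also pass to the maximum of $M^{O(1)}$ variables, because $M^{1/\ell}=e$. Lemma \ref{LemWick} and hypercontractivity give
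\begin{equation}\label{Nbound}
\|\Pi_M\CN_N\|\preceq\ell^3\qquad(2\le N\le\infty).
\end{equation}

\begin{lemma}\label{LemField}
Let $I\subset[0,M^2]$ be an interval, $\psi=\one_I(\sqrt L)\phi$ and $K\ge1$.
\begin{enumerate}
\item[(i)] We have $\|\psi\|_\infty^2\preceq\ell\,\sup_x\E|\psi(x)|^2\lesssim\ell^2$.
\item[(ii)] If $I\subset[0,K]$ and $R\ge K$, then $\|L\psi\|_\infty\preceq K^2\ell$ and
\[
\|(1-\Pi_R)\psi\Pi_K\|+\|\Pi_K\psi(1-\Pi_R)\|\preceq\ell\,(K/R)^\alpha.
\]
\item[(iii)] Let $I\subset(K,M]$, and let $\psi'=\one_{I'}(\sqrt L)\phi$ with $I'\subset[0,K]$ an interval. Let $E\le\Pi_M$ be a spectral projector of $L$, and $\kappa=\sup_x\|\one_{B(x,1/K)}E\|$. Then
\[
\|E\psi E\|+\|E\psi\overline{\psi'}E\|+\big\|E\big(|\psi|^2-\E|\psi|^2\big)E\big\|\preceq\ell^2\kappa.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the H\"older bound stated after \eqref{Diag}, the supremum of a function in the range of $\Pi_{M^2}$ is at most twice its maximum on a fixed net of size $M^{O(1)}$. Gaussian moment bounds then give (i).

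The same argument applies to $K^{-2}L\psi$ and to $e^{L/K^2}\psi$ when $I\subset[0,K]$. With \eqref{Heat} we get $\|\psi\|_{C^\alpha}\preceq K^\alpha\ell$. So (ii) follows from \eqref{Prod}, applied to $\psi$ and $\bar\psi$.

For (iii), we first show that a deterministic bounded function $y$ satisfies
\begin{equation}\label{Lin}
\|Ey\psi E\|\preceq\ell\kappa\|y\|_\infty.
\end{equation}
We apply \eqref{NCK} to $A_j=\lambda_j^{-1/2}Eye_jE$, for $\sqrt{\lambda_j}\in I$. Take $f\in L^2$ and put $\tilde f=yEf$. For $K'\ge K$ and $t=K'^{-2}$, Parseval's identity gives
\[
\sum_{K'<\sqrt{\lambda_j}\le2K'}\lambda_j^{-1}\|E(e_j\tilde f)\|^2\lesssim t\sum_je^{-2t\lambda_j}\|E(e_j\tilde f)\|^2=t\int_\CS\|E(p_t(z,\cdot)\tilde f)\|^2dz.
\]
Cover $\CS$ by balls of radius $1/K'$ with bounded overlap. By \eqref{Heat},
\[
\|Ep_t(z,\cdot)^{1/2}\|^2=\|Ep_t(z,\cdot)E\|\lesssim t^{-1}\kappa^2.
\]
So the sum above is $\lesssim\kappa^2\iint p_t(z,x)|\tilde f(x)|^2\,dx\,dz\lesssim\kappa^2\|y\|_\infty^2\|f\|^2$. There are $O(\ell)$ dyadic values of $K'$, and $A_j^*$ has the same form as $A_j$. This proves \eqref{Lin}.

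The first two bounds of (iii) follow, since $\psi'$ is independent of $\psi$ and $\|\psi'\|_\infty\preceq\ell$. For the third, let $\tilde\psi$ be an independent copy of $\psi$. By Jensen's inequality we may replace $\E|\psi|^2$ with $|\tilde\psi|^2$. Now $|\psi|^2-|\tilde\psi|^2=2\operatorname{Re}(\psi_+\overline{\psi_-})$, where $\psi_\pm=(\psi\pm\tilde\psi)/\sqrt2$ are independent copies of $\psi$. Apply \eqref{Lin} conditionally on $\psi_-$.
\end{proof}

\section{The square of the free field up to a commutator}\label{SSquare}

This section proves the precise form of \eqref{Heur}. We keep the notation $\ell=\log M$ and write $v=\Pi_M\phi$.

\begin{proposition}\label{PropKey}
For $M$ large there are a measurable function $R(\phi)\ge0$ and a self-adjoint operator $Q(\phi)$ on the range of $\Pi_M$, polynomial in $(v,\bar v)$, such that
\[
\Pi_M|v|^2\Pi_M\le R+i[L,Q],\qquad R\preceq\ell\log\ell.
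\]
Moreover, for $N\in[M,\infty]$, the derivative $\dot Q$ of $Q$ in the direction $\dot v=-i\big(Lv+\Pi_M\CN_N(\phi)\big)$ satisfies
\[
\|Q\|+\|\dot Q\|\preceq\ell^{-4}.
\]
\end{proposition}

\begin{proof}
We use a coarse frequency decomposition with ratio
\[
\Lambda=\ell^A,\qquad A=10+2\beta+2/\alpha.
\]
Set $P_{\le k}=\Pi_{\Lambda^k}$ for $k\ge1$ and $P_{\le k}=0$ for $k\le0$. Let $P_k=P_{\le k}-P_{\le k-1}$ and $P_{[k,k']}=P_k+\dots+P_{k'}$. We write $v_k=P_kv$, $v_{\le k}=P_{\le k}v$, and similarly for other functions. There are $O(\ell/\log\Lambda)$ nonzero blocks $v_k$, and all sums below run over these indices.

\medskip

\textit{Step 1 -- Bounds on the blocks.} By \eqref{Diag}, $\E|v_k(x)|^2\lesssim\log\Lambda$. So Lemma \ref{LemField}(i) gives
\begin{equation}\label{B1}
\max_k\|v_k\|_\infty^2\preceq\ell\log\ell.
\end{equation}
For $k\ge3$, apply Lemma \ref{LemField}(iii) with $E=P_{\le k-2}$ and $K=\Lambda^{k-1}$. Here $\kappa\lesssim\Lambda^{-1}$ by \eqref{Diag}. We obtain $\|Ev_kE\|\preceq\ell^2\Lambda^{-1}$ and $\|v_kE\|^2=\|E|v_k|^2E\|\preceq\log\Lambda$. Summing over $k$,
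\begin{equation}\label{B2}
\sum_k\|P_{\le k-2}v_kP_{\le k-2}\|\preceq1,\qquad\sum_k\|v_kP_{\le k-2}\|^2\preceq\ell.
\end{equation}
Note that $\|P_{\le k-2}v_k\|=\|v_kP_{\le k-2}\|$, since $P_{\le k-2}$ is real.

\medskip

\textit{Step 2 -- Reduction to a paraproduct.} For $y$ in the range of $\Pi_M$, write
\[
vy=\sum_mv_{\le m-4}\,y_m+\sum_kv_k\,y_{\le k+3}.
\]
By Lemma \ref{LemField}(ii), the operators $(1-P_{[m-1,m+1]})v_{\le m-4}P_m$ and $(1-P_{\le k+4})v_kP_{\le k+3}$ have norm $\preceq\ell\Lambda^{-\alpha}$. The sum of all these norms is $\preceq1$. Up to an operator of norm $\preceq1$ applied to $y$, and using the first bound of \eqref{B2}, we thus have $vy=Y_1+Y_2+Y_3$ with
\[
Y_1=\sum_mP_{[m-1,m+1]}(v_{\le m-4}y_m),\quad Y_2=\sum_kP_{[k-1,k+4]}(v_ky_{\le k+3}),\quad Y_3=\sum_kP_{\le k-2}(v_ky_{[k-1,k+3]}).
\]
Finite overlap and the Cauchy--Schwarz inequality give
\begin{align*}
\|Y_1\|^2&\le3\sum_m\|v_{\le m-4}y_m\|^2,\\
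\|Y_2\|^2&\le12\sum_k\Big(\|v_kP_{\le k-2}\|^2\|y\|^2+\|v_k\|_\infty^2\|y_{[k-1,k+3]}\|^2\Big),\\
\|Y_3\|^2&\le5\sum_k\|P_{\le k-2}v_k\|^2\,\|y\|^2.
\end{align*}
By \eqref{B1} and \eqref{B2}, there is $R_1\preceq\ell\log\ell$ such that, for all $y$,
\begin{equation}\label{Para}
\|vy\|^2\le R_1\|y\|^2+6\sum_m\|v_{\le m-4}y_m\|^2.
\end{equation}
For $k\ge3$ put
\[
D_k=|v_k|^2-\E|v_k|^2+2\operatorname{Re}\big(v_k\overline{v_{\le k-1}}\big).
\]
Telescoping, we get the pointwise bound
\[
|v_{\le m-4}|^2\le4\max_k\|v_k\|_\infty^2+\sigma_M+\sum_{3\le k\le m-4}D_k.
\]
So there is $R_2\preceq\ell\log\ell$ with
\begin{equation}\label{Red}
\Pi_M|v|^2\Pi_M\le R_2+6\sum_{3\le k\le m-4}A_{k,m},\qquad A_{k,m}=\Pi_MP_mD_kP_m\Pi_M.
\end{equation}
This sum has at most $\ell^2$ terms.

\medskip

\textit{Step 3 -- Averaging along the linear flow.} Fix a real even Schwartz function $\chi$ with $\int\chi=1$ and with Fourier transform supported in $(-1,1)$. Set $\omega_k=\Lambda^{2k+1}$ and $A_{k,m}(r)=e^{irL}A_{k,m}e^{-irL}$. Define the self-adjoint operators
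\[
\bar A_{k,m}=\int_\R\chi(s)A_{k,m}(s/\omega_k)\,ds,\qquad Q_{k,m}=-\int_\R\chi(s)\int_0^{s/\omega_k}A_{k,m}(r)\,dr\,ds.
\]
Then $A_{k,m}=\bar A_{k,m}+i[L,Q_{k,m}]$.

The operator $\bar A_{k,m}$ only couples eigenvalues of $L$ at distance less than $\omega_k$. It is block tridiagonal for the partition of the spectrum into intervals of length $\omega_k$. Hence
\[
\|\bar A_{k,m}\|\lesssim\max_E\|ED_kE\|,
\]
where $E$ runs over $O(M^2)$ projectors of the form $\one_J(L)P_m\Pi_M$, with $|J|=2\omega_k$. On the range of $P_m$ we have $\sqrt L>\Lambda^{k+3}$. So each nonzero $E$ is dominated by $\one_{[a,a+w]}(\sqrt L)$, with $\Lambda^{k+3}\le a\le M$ and $w=\Lambda^{k-2}\ge\Lambda$. Proposition \ref{PropWin}(i) with $r=\Lambda^{1-k}$ gives
\[
\sup_x\|\one_{B(x,r)}E\|\lesssim\Lambda^{-1/2}+\Lambda^{-4}+\ell^\beta\Lambda^{-1}\lesssim\ell^{-5}.
\]
By Lemma \ref{LemField}(iii) with $K=\Lambda^{k-1}$, we get $\|\bar A_{k,m}\|\preceq\ell^{-3}$. In view of \eqref{Red}, the first claim holds with
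\[
R=R_2+6\sum\|\bar A_{k,m}\|,\qquad Q=6\sum Q_{k,m}.
\]

\textit{Step 4 -- Size of the corrector.} The operator $Q_{k,m}$ depends linearly on $D_k$, with $\|Q_{k,m}\|\lesssim\omega_k^{-1}\|D_k\|_\infty$. We have $\|D_k\|_\infty\preceq\ell^2$. For $j\in\{k-1,k\}$, Lemma \ref{LemField}(ii), \eqref{Diag} and \eqref{Nbound} give
\[
\|\dot v_{\le j}\|_\infty\le\|Lv_{\le j}\|_\infty+C\Lambda^k\|\Pi_M\CN_N\|\preceq\Lambda^{2k}\ell^3.
\]
Since $D_k=|v_{\le k}|^2-|v_{\le k-1}|^2-\E|v_k|^2$, it follows that $\|\dot D_k\|_\infty\preceq\Lambda^{2k}\ell^4$. Therefore $\|Q\|+\|\dot Q\|\preceq\ell^6\Lambda^{-1}\le\ell^{-4}$.
\end{proof}

\section{Construction of the dynamics}\label{SDyn}

We treat the truncated and the limiting equations together.

\begin{definition}
Let $N\in[2,\infty]$ and $b\ge1$, and let $\PP$ be a measure of total mass at most $1$ on some measurable space. An $(N,b)$-solution is a measurable map $u$ from this space to $C(\R,\CH^{-1})$ with two properties.
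\begin{itemize}
\item For each $t$, the law of $u(t)$ has a density with respect to $\mu$ whose $L^2(\mu)$ norm is at most $b$.
\item Almost surely, for all $t$,
\[
u(t)=e^{-itL}u(0)-i\int_0^te^{-i(t-s)L}\Pi_N\CN_N(u(s))\,ds,\qquad\text{where }\Pi_\infty=1.
\]
\end{itemize}
\end{definition}

By Fubini's theorem, the integral is well defined and does not depend on the version of $\CN_\infty$. For any measurable function $X$ we have
\begin{equation}\label{Dom}
\|X(u(t))\|_{L^p(\PP)}\le b\,\|X\|_{L^{2p}(\mu)}.
\end{equation}
Constants may now depend on $b$, but never on $N$. For $M\le N$, the projection $v=\Pi_Mu$ solves
\begin{equation}\label{Proj}
i\partial_tv=Lv+\Pi_M\big[(|v|^2-2\sigma_M)v\big]+F(u),\qquad F=\Pi_M(\CN_N-\CN_M).
\end{equation}

\subsection{The forcing from high frequencies}

We set $c_0=10^{-3}$.

\begin{proposition}\label{PropForce}
For any $(N,b)$-solution $u$, any $t_0\in\R$ and any large $M\le N$,
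\[
\int\sup_{t_0\le t\le t_0+1}\Big\|\int_{t_0}^te^{isL}F(u(s))\,ds\Big\|\,d\PP\lesssim M^{-3c_0}.
\]
\end{proposition}

\begin{proof}
Put $\theta=M^{-1/100}$, $K=M/\theta$ and $N_1=\min(N,K)$. By Lemma \ref{LemWick} and \eqref{Dom}, replacing $F$ with $F_1=\Pi_M(\CN_{N_1}-\CN_M)$ costs $O(\theta\ell)$.

\medskip

\textit{Step 1 -- Reduction to the linear flow.} Let $\delta=1/M$ and $g(s)=e^{isL}F_1(u(s))$. Replacing $g(s)$ with $\delta^{-1}\int_0^\delta g(s+r)\,dr$ changes $\int_{t_0}^tg$ by at most $2\delta^{1/2}\|g\|_{L^2([t_0,t_0+2],L^2)}$. By \eqref{Nbound}, the mean of this error is $O(\delta^{1/2}\ell^3)$. Next,
\[
\|F_1(\phi)-F_1(\phi')\|\lesssim\big(S_1(\phi)+S_1(\phi')\big)\|\Pi_{N_1}(\phi-\phi')\|,\qquad S_1=\ell+\|\Pi_M\phi\|_\infty^2+\|\Pi_{N_1}\phi\|_\infty^2\preceq\ell^2,
\]
and
\[
\big\|\Pi_{N_1}\big(u(s+r)-e^{-irL}u(s)\big)\big\|\le\int_s^{s+r}\|\Pi_{N_1}\CN_N(u(s'))\|\,ds'.
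\]
As $e^{-irL}$ preserves $\mu$, the bound \eqref{Dom} also holds for $e^{-irL}u(s)$. So replacing $u(s+r)$ with $e^{-irL}u(s)$ costs $O(\delta\ell^5)$ in mean. We are left with $\int_{t_0}^te^{isL}\bar F(u(s))\,ds$, where
\[
\bar F(\phi)=\frac1\delta\int_0^\delta e^{irL}F_1(e^{-irL}\phi)\,dr.
\]
By \eqref{Dom}, it suffices to prove that $\E\|\bar F\|^2\lesssim\theta\ell^2$ under $\mu$.

\medskip

\textit{Step 2 -- A Gaussian computation.} For $\mathbf j=(j_0,j_1,j_2,j_3)$ write
\[
\Gamma_{\mathbf j}=\int_\CS e_{j_0}e_{j_1}e_{j_2}e_{j_3},\qquad\Theta_{\mathbf j}=\lambda_{j_0}-\lambda_{j_1}+\lambda_{j_2}-\lambda_{j_3}.
\]
Orthogonality of the Wick monomials ${:}g_{j_1}\bar g_{j_2}g_{j_3}{:}$ gives
\[
\E\|\bar F\|^2\lesssim\sum_{\mathbf j}\frac{\Gamma_{\mathbf j}^2}{\lambda_{j_1}\lambda_{j_2}\lambda_{j_3}}\min\big(1,(\delta\Theta_{\mathbf j})^{-2}\big),
\]
where the sum is over $\lambda_{j_0}\le M^2<\max(\lambda_{j_1},\lambda_{j_2},\lambda_{j_3})\le K^2$. Relabel $j_1,j_2,j_3$ as $p,q,n$, with $\lambda_p\ge\lambda_q\ge\lambda_n$. We split the sum into three parts.

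First consider the terms with $|\Theta_{\mathbf j}|\ge M^{3/2}$. By Parseval's identity in $j_0$, they contribute $\lesssim M^{-1}\int\sigma_K^3\lesssim\ell^3/M$.

Next consider the terms with $\lambda_p\le(1+\theta)M^2$. By the $L^\infty$ bound of Proposition \ref{PropWin}(ii), the interval $[M^2,(1+\theta)M^2]$ contains $O(\theta M^2)$ eigenvalues. Parseval's identity in $j_0$ then bounds the contribution by $O(\theta\ell^2)$.

In the remaining terms we have $\lambda_q\ge a_*^2$, where $a_*=\theta^{1/2}M/2$. Indeed, otherwise $|\Theta_{\mathbf j}|\ge\theta M^2/2\ge M^{3/2}$. Cover $[a_*^2,K^2]$ by $O(K^{1/2})$ intervals of length $K^{3/2}$. Fix $n$, and fix the two intervals containing $\lambda_p$ and $\lambda_q$, with spectral projectors $E_1$ and $E_2$. Since $|\Theta_{\mathbf j}|<M^{3/2}$, the eigenvalue $\lambda_{j_0}$ is then confined to $O(1)$ intervals of length $K^{3/2}$. Let $E_0$ be the projector on one of them. Summing over the three full windows and using Schur's test, we find
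\[
\sum_{j_0,p,q}\Gamma_{\mathbf j}^2=\iint E_0(x,y)E_1(x,y)E_2(x,y)e_n(x)e_n(y)\,dx\,dy\le\sup_x\|E_0(x,\cdot)\|_2\|E_1(x,\cdot)\|_4\|E_2(x,\cdot)\|_4.
\]
For a projector, $\|E(x,\cdot)\|_r\le\|E\|_{L^2\to L^r}\|E\|_{L^2\to L^\infty}$. By Proposition \ref{PropWin}(ii), the right hand side above is therefore $\lesssim K^{27/8}a_*^{-1/2}$. There are $O(K)$ pairs of intervals, $\lambda_p\lambda_q\ge a_*^4$, and $\sum_n\lambda_n^{-1}\lesssim\ell$. So these terms contribute
\[
\lesssim\ell\,K^{35/8}a_*^{-9/2}\lesssim\ell\,M^{-1/20}.\qedhere
\]
\end{proof}

\subsection{An Osgood estimate}

\begin{proposition}\label{PropStep}
There is $\tau=\tau(b)>0$ such that the following holds for $M$ large. Let $u$ and $u'$ be an $(N,b)$-solution and an $(N',b)$-solution on the same space, with $N,N'\ge M$. Let $J=[t_0,t_0+\tau/\log\log M]$. Outside a set of measure at most $M^{-c_0}$,
\[
\sup_{t\in J}\|\Pi_M(u-u')(t)\|\le M^{c_0/4}\Big(\|\Pi_M(u-u')(t_0)\|+M^{-c_0}\Big).
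\]
\end{proposition}

\begin{proof}
Let $v=\Pi_Mu$, $v'=\Pi_Mu'$ and $z=v-v'$. Denote by $F,F'$ the forcings in \eqref{Proj}, and set
\[
f(t)=-i\int_{t_0}^te^{-i(t-s)L}\big(F(u(s))-F'(u'(s))\big)ds,\qquad y=z-f.
\]
Since $|v|^2v-|v'|^2v'=(|v|^2+|v'|^2)z+vv'\bar z$, we have
\[
i\partial_ty=Ly+\Pi_M\big[(|v|^2+|v'|^2-2\sigma_M)z+vv'\bar z\big].
\]
Put $S=\|v\|_\infty^2+\|v'\|_\infty^2+\|\sigma_M\|_\infty$. The real potential acting on $y$ does not change $\|y\|$, so
\[
\frac d{dt}\|y\|^2\le\|vy\|^2+\|v'y\|^2+CS\|f\|\,\|y\|.
\]
With the notation of Proposition \ref{PropKey}, set $\mathbf R=R(u)+R(u')$ and $\mathbf Q=Q(u)+Q(u')$. The path $\mathbf Q$ is absolutely continuous, and
\[
\frac d{dt}\langle\mathbf Qy,y\rangle=\langle i[L,\mathbf Q]y,y\rangle+\langle\dot{\mathbf Q}y,y\rangle+O\big(S\|\mathbf Q\|(\|y\|+\|f\|)\|y\|\big).
\]
Hence the modified energy $\mathcal E=\|y\|^2-\langle\mathbf Qy,y\rangle$ satisfies
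\begin{equation}\label{Energy}
\frac{d\mathcal E}{dt}\le\big(\mathbf R+\|\dot{\mathbf Q}\|+CS\|\mathbf Q\|\big)\|y\|^2+CS(1+\|\mathbf Q\|)\|f\|\,\|y\|.
\end{equation}

If a nonnegative process satisfies $\|X(t)\|_{L^\ell(\PP)}\le a$ for all $t$, then $\int_JX\le e|J|a$ outside a set of measure $e^{-\ell}=1/M$. This follows from the inequalities of Minkowski and Markov. We combine this remark with \eqref{Dom}, Lemma \ref{LemField}(i) and Propositions \ref{PropKey} and \ref{PropForce}. Outside a set of measure $O(M^{-2c_0})$,
\[
\int_J\mathbf R\le C\tau\ell,\qquad\int_JS\le C\ell^2,\qquad\|\mathbf Q(t_0)\|+\int_J\|\dot{\mathbf Q}\|\le C\ell^{-4},\qquad\sup_J\|f\|\le M^{-c_0},
\]
where $C$ does not depend on $\tau\le1$. In particular $\sup_J\|\mathbf Q\|\le C\ell^{-4}$, so $\mathcal E$ is comparable to $\|y\|^2$ on $J$. Gronwall's lemma applied to \eqref{Energy} gives
\[
\sup_J\|y\|\le Ce^{C\tau\ell}\big(\|z(t_0)\|+\ell^2M^{-c_0}\big).
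\]
Choose $\tau$ with $C\tau\le c_0/8$, and take $M$ large.
\end{proof}

\begin{theorem}\label{ThmStab}
For all $b\ge1$ and $s,T>0$ there is $\gamma>0$ such that the following holds for $M$ large. If $u,u'$ are as in Proposition \ref{PropStep} and $u(0)=u'(0)$, then
\[
\PP\Big(\sup_{|t|\le T}\|u(t)-u'(t)\|_{\CH^{-s}}>e^{-(\log M)^\gamma}\Big)\le\frac12e^{-(\log M)^\gamma}.
\]
\end{theorem}

\begin{proof}
The symmetry $u(t)\mapsto\overline{u(-t)}$ allows us to consider only $t\ge0$. Define
\[
M_j=M^{2^{-j}},\qquad x_j=\log\log M_j=x_0-j\log2,\qquad t_0=0,\qquad t_{j+1}=t_j+\tau/x_j.
\]
Let $\eta=\frac12e^{-T/\tau}$, and let $n$ be the largest integer with $x_n\ge\eta x_0$. For $M$ large we have $x_n\le2\eta x_0$, so
\[
t_{n+1}=\sum_{j=0}^n\frac\tau{x_j}\ge\tau\log\frac{x_0}{x_n}\ge T.
\]
Moreover $M_n\ge M_*:=\exp((\log M)^\eta)$.

Apply Proposition \ref{PropStep} with parameter $M_j$ on $[t_j,t_{j+1}]$, for $0\le j\le n$. The exceptional sets have total measure at most $2M_*^{-c_0}$. Outside them, the bound $\|\Pi_{M_j}(u-u')(t_j)\|\le M_j^{-c_0}$ implies
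\[
\sup_{[t_j,t_{j+1}]}\|\Pi_{M_j}(u-u')\|\le2M_j^{-3c_0/4}\le M_{j+1}^{-c_0}.
\]
The hypothesis holds for $j=0$ and is passed on from $j$ to $j+1$. Hence $\sup_{[0,T]}\|\Pi_{M_*}(u-u')\|\le M_*^{-c_0/2}$.

It remains to treat the high frequencies. Duhamel's formula, Lemma \ref{LemWick} and \eqref{Dom} give
\[
\int\sup_{[0,T]}\|\Pi_Ku\|\,d\PP\lesssim(1+T)\log^{3/2}K\qquad(K\ge2).
\]
By dyadic summation, the mean of $\sup_{[0,T]}\|(1-\Pi_{M_*})u\|_{\CH^{-s}}$ is $O(M_*^{-s/2})$, and the same holds for $u'$. Markov's inequality gives the result with $\gamma=\eta/2$.
\end{proof}

\subsection{Proof of the main theorem}

\textit{Convergence.} Let $N\le N'<\infty$, and let $\PP=\rho_N\wedge\rho_{N'}$ be the measure whose density is the minimum of the two densities. Its images by $\Phi^N_t$ and $\Phi^{N'}_t$ are at most $\rho_N$ and $\rho_{N'}$ respectively. By \eqref{Gibbs}, Theorem \ref{ThmStab} applies to $\Phi^N\phi$ and $\Phi^{N'}\phi$, with $M=N$ and a fixed $b$. Since $\|\PP-\rho\|_{TV}\lesssim N^{-1/2}$, we get for $N$ large
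\[
\rho\Big(\sup_{|t|\le T}\|\Phi^N_t\phi-\Phi_t^{N'}\phi\|_{\CH^{-s}}>e^{-(\log N)^\gamma}\Big)\le e^{-(\log N)^\gamma}.
\]
The right hand side is summable over dyadic $N$. So $\Phi^{2^n}\phi$ converges almost surely in $C(\R,\CH^{-s})$ for every $s>0$, and we call $\Phi\phi$ the limit. Letting $N'\to\infty$ along powers of two gives (i).

\medskip

\textit{Invariance and the equation.} Since $\Phi_t^N$ preserves $\rho_N$ and $\rho_N\to\rho$ in total variation, $\Phi_t$ preserves $\rho$. Now fix $M\le K$, and let $N\ge K$ be dyadic. Under $\rho\wedge\rho_N$, Lemma \ref{LemWick} and \eqref{Dom} show that
\[
\int_{-T}^T\Big(\|\Pi_M(\CN_N-\CN_K)(\Phi^N_s\phi)\|+\|\Pi_M(\CN_\infty-\CN_K)(\Phi_s\phi)\|\Big)ds
\]
has mean $O(TMK^{-1}\log K)$. The map $\Pi_M\CN_K$ is continuous on $\CH^{-1}$. We can therefore let $N\to\infty$ and then $K\to\infty$ in the Duhamel formula for $\Pi_M\Phi^N\phi$, with convergence in probability. As $M$ is arbitrary, $\Phi\phi$ solves \eqref{NLS}.

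\medskip

\textit{Uniqueness and the group property.} Let $u$ be as in (iii), and write the law of $u(0)$ as $g\rho$. Restrict the probability measure to the event $\{g(u(0))\le n\}$. The law of $\Phi_t(u(0))$ is then at most $n\rho$. So $u$ and $\Phi(u(0))$ are both $(\infty,b)$-solutions for some $b$, with the same initial value. Letting $M\to\infty$ in Theorem \ref{ThmStab} shows that they coincide on this event, and we let $n\to\infty$. This proves (iii). Applying (iii) to $u(t)=\Phi_{t+t'}\phi$ under $\rho$ gives the group property and completes the proof of (ii). \qed

\end{document}
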